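\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\one}{\mathbf 1}
\newcommand{\ve}{\varepsilon}
\newcommand{\SL}{\operatorname{SL}}

\begin{document}
\title[Lattices with non-dense diagonal orbit]{The dimension of the set of lattices with non-dense diagonal orbit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be the positive diagonal group acting on $X=\SL_d(\R)/\SL_d(\Z)$. We prove that for all sufficiently large $d$ the set of points with non-dense $A$-orbit has Hausdorff dimension exactly $(d-1)^2$. Apart from a set of dimension at most $(d-1)^2-2d/5$, it consists of lattices which split, up to finite index, along a coordinate axis and the complementary coordinate hyperplane. For every $d\ge3$ its dimension lies between $(d-1)^2$ and $d(d-1)$. The main step is an estimate showing that the action of rank $d-1$ can hide much less entropy in the cusp than a single flow can.
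\end{abstract}
\maketitle

\section{Introduction}

Let $d\ge3$ and $[d]=\{1,\dots,d\}$. We write $X=\SL_d(\R)/\SL_d(\Z)$ for the space of unimodular lattices in $\R^d$, $\mu_X$ for its invariant probability measure, and $x^*$ for the lattice dual to $x$. Distances in $X$ come from a right-invariant Riemannian metric, $\dim$ is Hausdorff dimension, and $\|\cdot\|$ is the supremum norm. For $t\in\R^d$ put
\[
\bar t=\tfrac1d(t_1+\dots+t_d),\qquad a_t=\operatorname{diag}\big(e^{t_1-\bar t},\dots,e^{t_d-\bar t}\big),
\]
and let $A=\{a_t:t\in\R^d\}$. Our subject is the set
\[
\cN=\{x\in X:\overline{Ax}\ne X\}.
\]

By ergodicity $\mu_X(\cN)=0$, and one would like to know $\dim\cN$. For a one-parameter subgroup of $A$ the analogous set has the full dimension $d^2-1$, see \cite{KM,K}. The whole group is expected to behave very differently. Margulis \cite{Mar} conjectured that orbit closures of higher rank diagonal actions are homogeneous unless a rank one factor is present. The literal statement has exceptions \cite{Mau,Sh}, but it suggests that $\dim\cN$ should be decided by algebraic examples.

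The largest such examples are the following. Let $\cR$ be the set of $x\in X$ such that, for some $i$, both $x$ and $x^*$ contain a nonzero vector on the axis $\R e_i$. This is a countable union of orbits of block diagonal groups with blocks of sizes $d-1$ and $1$, so $\dim\cR=(d-1)^2$. The product of the lengths of the two vectors is constant along $Ax$. Hence they stay bounded along any convergent sequence in $Ax$, and every lattice in $\overline{Ax}$ has a nonzero vector on $\R e_i$. Thus $\cR\subset\cN$.

Einsiedler, Katok and Lindenstrauss \cite{EKL}, building on \cite{EKat}, classified the $A$-invariant measures of positive entropy. They deduced that the lattices with \emph{bounded} orbit form a set of dimension $d-1$. That argument does not reach $\cN$, because a non-dense orbit may spend almost all of its time in the cusp, as the orbits in $\cR$ do. The known bounds on entropy in the cusp \cite{EKad,KKLM} concern a single flow, and allow the cusp to carry the proportion $1-1/d$ of the maximal entropy. As far as we know, $\dim\cN$ has not been determined for any $d\ge3$.

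Our main theorem determines it in high dimensions, and identifies the part of $\cN$ of top dimension.

\begin{thm}\label{main}
There is $d_0$ such that for all $d\ge d_0$
\[
\dim(\cN\smallsetminus\cR)\le(d-1)^2-\tfrac25d .
\]
In particular, $\dim\cN=(d-1)^2$.
\end{thm}

The value of $d_0$ given by the proof is very large. For the remaining $d$ we do not obtain the exact dimension, only the codimension up to a factor of two.

\begin{thm}\label{alld}
For every $d\ge3$ one has $(d-1)^2\le\dim\cN\le d(d-1)$.
\end{thm}

Shapira \cite{Sh}, in his solution of a problem of Cassels, showed that if $Ax$ is dense then the products $\prod_i(v_i+w_i)$, $v\in x$, are dense in $\R$ for \emph{every} $w\in\R^d$. So we have an immediate consequence.

\begin{cor}
The lattices for which these products fail to be dense for some $w$ form a set of codimension at least $d-1$ in $X$, and at least $2(d-1)$ if $d\ge d_0$.
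\end{cor}

Theorem \ref{main} will be derived from the next statement, in which $\delta(x)$ is the smallest norm of a nonzero vector of $x$ or of $x^*$.

\begin{thm}\label{shallow}
For every $L\ge1$ there are $\ve\in(0,1)$ and $d_1$ with the following property. If $d\ge d_1$ and $U\subset X$ is non-empty and open, then for all large $R$
\begin{equation}\label{shset}
\mu_X\big(\{x: a_tx\notin U\text{ and }\delta(a_tx)\ge e^{-\ve R}\text{ whenever }\|t\|\le R\}\big)\le e^{-LdR}.
\end{equation}
\end{thm}

Two features matter here: $L$ is arbitrary, and $\ve$ does not depend on $d$. The estimates for a single flow correspond to a bounded $L$.

The idea of the proof is that a short vector imposes linear relations on the digits of the lattice, and that all these relations should be present for many nearby parallel trajectories at once. Moving the trajectory shifts different blocks of digits against each other. The relations then survive only if there are many more of them than one trajectory requires. This uses a finitary form of the product structure of leafwise measures discovered by Einsiedler and Katok \cite{EKat}. The link between short vectors and loss of entropy goes back to \cite{EKad,KKLM}, and our depth function is of the type introduced in \cite{EMM,BQ}.

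In \S\ref{deduce} we derive Theorem \ref{main} from Theorem \ref{shallow}. The tools for predicting digits are developed in \S\S\ref{depth}--\ref{digits}. Theorems \ref{alld} and \ref{shallow} are proved in \S\ref{pfalld} and \S\ref{pfshallow}. Implied constants may depend on $d$ and on sets and weights that have been fixed, but never on the parameters $T$, $R$, $\tau$ below.

\section{Deducing Theorem \ref{main} from Theorem \ref{shallow}}\label{deduce}

Put $\sigma=10^{-3}$ and take $\ve$ from Theorem \ref{shallow} with $L=6/\sigma$. Let $\beta=\ve\sigma/4$ and $K=\lceil4/\beta\rceil$. These numbers are absolute, and we assume that $d$ is large in terms of them. Fix a non-empty open set $U$ and a compact set $\Omega\subset X$ closed under $x\mapsto x^*$. By countable stability, it is enough to bound the dimension of the set of $x\in\Omega\smallsetminus\cR$ with $Ax\cap U=\varnothing$.

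Call a sequence of sets $\mathcal B_T\subset\Omega$, $T\in\mathbb N$, \emph{thin} if for some $\rho>0$ the $\rho e^{-T}$-neighborhood of $\mathcal B_T$ has measure $O(e^{-2.4dT})$. Then $\mathcal B_T$ is covered by $O(e^{(d^2-1-2.4d)T})$ balls of radius $e^{-T}$, so
\begin{equation}\label{limsup}
\dim\limsup_T\mathcal B_T\le d^2-1-2.4d<(d-1)^2-\tfrac25d .
\end{equation}

We need three definitions at scale $T$. For $S\subset[d]$ let
\[
\mathcal C_S=\{t: t_j\in[T-\sigma T,T]\text{ for }j\in S,\ \ t_i\in[0,\sigma T]\text{ for }i\notin S\}.
\]
A nonzero vector $v$ is \emph{short} if $\|a_tv\|<e^{-\beta T}$ for some $t\in[0,T]^d$. It is \emph{$(\theta,E)$-flat}, for $E\subset[d]$, if
\[
\|v\|\le e^{\theta T}\qquad\text{and}\qquad|v_j|\le e^{(\theta-1)T}\ \text{ for all }j\notin E .
\]
Note that $(a_tx)^*=a_{-t}x^*$, and that $a_{-t}=a_{(T,\dots,T)-t}$. The map $t\mapsto(T,\dots,T)-t$ preserves $[0,T]^d$ and exchanges $\mathcal C_S$ with $\mathcal C_{[d]\smallsetminus S}$.

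\begin{lem}\label{thin}
Each of the following conditions on $x\in\Omega$ defines a thin sequence.
\begin{enumerate}
\item $Ax\cap U=\varnothing$, and for some $S$ one has $\delta(a_tx)\ge e^{-\beta T}$ for all $t\in\mathcal C_S$.
\item $x$ or $x^*$ contains $K$ linearly independent short vectors.
\item For $y=x$ or $y=x^*$ and some $E$ with $|E|\le4K$, there are $(0.01,E)$-flat vectors $v\in y$, $\varphi\in y^*$, and a $(0.51,E)$-flat vector $v'\in y$ not proportional to $v$.
\end{enumerate}
\end{lem}

\begin{proof}
Conjugation by $a_t$ with $t\in[0,T]^d$ expands by at most $e^T$. So a $\rho e^{-T}$-perturbation of $x$ changes the inequalities in all three conditions by bounded factors only. If $\rho$ is small, the perturbed point still avoids a fixed smaller open set $U'$ at all times $t\in[0,T]^d$. We may therefore estimate the measures of the sets themselves, with these modifications. Duality preserves $\mu_X$, so in (2) and (3) we need only treat $x$.

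(1) The cube $\mathcal C_S$ is a translate of $\{\|t\|\le R\}$ with $R=\sigma T/2$, and $\ve R=2\beta T$. By Theorem \ref{shallow} and invariance of $\mu_X$, the measure is at most $2^de^{-3dT}$.

(2) The short vectors lie in a set of volume $V=O(T^de^{-\beta dT})$. Since $K<d$, the mean number of linearly independent $K$-tuples of lattice vectors in such a set is $V^K$ \cite{R}. This is $O(e^{-3dT})$.

(3) Write $x=g\Z^d$ with $g$ in a fixed compact set, and let $r_1,\dots,r_d$ be the rows of $g$. We have $v=gp$, $v'=gp'$ and $q=\sum_l\varphi_lr_l$ for nonzero integer vectors with $\|p\|,\|q\|\ll e^{0.01T}$ and $\|p'\|\ll e^{0.51T}$. Fix $E,p,p',q$ and put $\Delta=\|p\wedge p'\|\ge1$. The conditions are insensitive to multiplying $g$ by a scalar in $[1,2]$, so we may use Lebesgue measure on a bounded set of $d\times d$ matrices.

Each row $r_j$ with $j\notin E$ satisfies $|r_j\cdot p|\ll e^{-0.99T}$ and $|r_j\cdot p'|\ll e^{-0.49T}$. This confines it to a set of measure $O(e^{-1.48T}/\Delta)$. Next, $|\varphi_l|\gg1$ for some $l\in E$. The row $r_l$ then lies within $O(e^{-0.99T})$ of the span of $q$ and the other rows indexed by $E$. So the total measure is
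\[
\ll e^{-2.47(d-|E|)T}\Delta^{-(d-|E|)}.
\]
There are $O(e^{0.02dT})$ pairs $(p,q)$. If $p_l\ne0$, then $p'$ is determined by $p'_l$ and the integers $p_lp'_i-p_ip'_l$. So for given $p$ there are $O(e^{0.51T}\Delta^{d-1})$ vectors $p'$ with $\|p\wedge p'\|\le2\Delta$. Summing over dyadic $\Delta\ll e^{T}$ gives $O\big(e^{(-2.45d+20K)T}\big)$, which is $O(e^{-2.4dT})$ for large $d$.
\end{proof}

We also use an elementary fact. Let $V\subset\R^d$ be a subspace of dimension at most $K$, and let $F\subset[d]$. Then there is $B\subset F$ with $|B|\le K$ such that
\[
\max_{j\in F}|v_j|\le K\max_{j\in B}|v_j|\qquad\text{for all }v\in V .
\]
Indeed, among the coordinate functionals on $V$ indexed by $F$, choose a basis of their span with maximal determinant, and apply Cramer's rule. We say that $B$ \emph{controls $V$ on $F$}.

\begin{proof}[Proof of Theorem \ref{main}]
Let $x\in\Omega$ satisfy $Ax\cap U=\varnothing$, and suppose that for all large $T$ none of the conditions of Lemma \ref{thin} holds. In view of \eqref{limsup}, it suffices to prove that $x\in\cR$.

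Fix a large $T$. Let $V$ and $V^*$ be the spans of the short vectors of $x$ and of $x^*$. They have dimension less than $K$. Take $S\subset[d]$ and put $\kappa=|S|/d$. On $\mathcal C_S$ we have $|\bar t-\kappa T|\le\sigma T$. Since condition (1) fails, at least one of the following holds:
\begin{itemize}
\item[(a)] there is a nonzero $v\in x\cap V$ with $\|v\|\le e^{(\kappa+2\sigma)T}$ and $|v_j|\le e^{(\kappa+2\sigma-1)T}$ for $j\in S$;
\item[(b)] there is a nonzero $\varphi\in x^*\cap V^*$ with $\|\varphi\|\le e^{(1-\kappa+2\sigma)T}$ and $|\varphi_l|\le e^{(2\sigma-\kappa)T}$ for $l\notin S$.
\end{itemize}
This dichotomy and conditions (2), (3) are symmetric in $x$ and $x^*$. Recall also that all nonzero vectors of $x$ and $x^*$ have norm $\gg1$.

\smallskip\noindent\emph{Step 1: flat vectors exist.}
Let $E_1$ control $V^*$ on $[d]$, and let $B$ control $V$ on $[d]\smallsetminus E_1$. Choose $S\supset B$ disjoint from $E_1$ with $0.005\le\kappa\le0.006$. Alternative (b) would give $\|\varphi\|\ll e^{-0.003T}$, which is impossible. So (a) holds, and by the choice of $B$ the vector $v$ is $(0.009,E_1)$-flat. By symmetry $x^*$ contains a $(0.009,E_2)$-flat vector $\varphi$ with $|E_2|\le K$. Put $E=E_1\cup E_2$.

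\smallskip\noindent\emph{Step 2: they are close to the same axis.}
Let $|v_i|=\|v\|$, so that $i\in E$. Now let $B$ control $V$ on $[d]\smallsetminus E$, and let $B^*$ control $V^*$ on $[d]\smallsetminus(E\cup B)$. Choose $S$ with $0.499\le\kappa\le0.5$ which contains $B\cup\{i\}$ and is disjoint from $B^*\cup(E\smallsetminus\{i\})$.

Suppose that (a) holds with a vector $v'$. Then $v'$ is $(0.51,E)$-flat. Since condition (3) fails, $v'$ is proportional to $v$. So $\|v'\|=|v'_i|\le e^{-0.49T}$, a contradiction.

Hence (b) holds with a vector $\varphi'$. It is $(0.51,E\cup B)$-flat, and so is proportional to $\varphi$. Since $|\varphi'_l|\le e^{-0.49T}$ for $l\in E\smallsetminus\{i\}$, the line $\R\varphi$ makes an angle $O(e^{-0.49T})$ with $\R e_i$. Exchanging the roles of $x$ and $x^*$, we get the same for $\R v$.

\smallskip\noindent\emph{Step 3: they do not change.}
Write $v_T,\varphi_T,E_T$ for the objects found at scale $T$. At this scale $v_{T+1}$ and $\varphi_{T+1}$ are $(0.51,E_T\cup E_{T+1})$-flat. Since condition (3) fails, they are proportional to $v_T$ and $\varphi_T$ respectively. So the two lines are eventually independent of $T$. By Step 2 both equal the same coordinate axis, and $x\in\cR$.
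\end{proof}

\section{Depth in the cusp and regular times}\label{depth}

Give $\bigwedge^k\R^d$ the supremum norm in the basis $e_I$, $|I|=k$. Let $\alpha_k(x)$ be the maximum of $\|w\|^{-1}$ over nonzero $w=v_1\wedge\dots\wedge v_k$ with $v_i\in x$; we call such $w$ \emph{$k$-vectors of $x$}. Put $\alpha_0=\alpha_d=1$. Fix a strictly concave sequence $c_0,\dots,c_d$ with $c_0=c_d=0$, and define
\[
\psi(x)=\max_{0<k<d}c_k^{-1}\log\alpha_k(x).
\]
By Minkowski's theorem each $\alpha_k$ is bounded below, and by Mahler's criterion the sets $\{\psi\le C\}$ are compact. The function $t\mapsto\psi(a_tx)$ is Lipschitz. It is locally obtained by taking maxima and minima of finitely many affine functions $-c_k^{-1}\log|(a_tw)_I|$, whose gradients are
\begin{equation}\label{grad}
-c_k^{-1}\big(\one_I-\tfrac kd\one_{[d]}\big),\qquad k=|I|.
\end{equation}
Here $\one_I$ is the indicator vector of $I$. Different sets $I$ give different gradients.

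\begin{lem}\label{isolation}
There is $c>0$ with the following property. Suppose that $\psi(x)\ge0$, and that $w$ is a $k$-vector of $x$ with $\|w\|=e^{-c_k\psi(x)}$. Then every $k$-vector $w'$ of $x$ not proportional to $w$ satisfies $\|w'\|\gg e^{c\psi(x)}\|w\|$.
\end{lem}

\begin{proof}
The corresponding subspaces have intersection of dimension $k-j$ and sum of dimension $k+j$, with $j\ge1$. By submodularity of covolumes \cite[Lemma 5.6]{EMM},
\[
\|w\|\,\|w'\|\gg\big(\alpha_{k-j}(x)\alpha_{k+j}(x)\big)^{-1}\ge e^{-(c_{k-j}+c_{k+j})\psi(x)}.
\]
It remains to use $c_{k-j}+c_{k+j}<2c_k$.
\end{proof}

Let $C_0$ be a large constant, depending only on $d$ and the weights. Given $\tau\ge1$, say that $t$ is \emph{regular of type $I$} for $x$ if $\psi(a_tx)\ge C_0$ and there is a $k$-vector $w$ of $x$, $k=|I|$, such that
\begin{equation}\label{regular}
e^{-c_k\psi(a_{t'}x)}=\|a_{t'}w\|=|(a_{t'}w)_I|\qquad\text{whenever }\|t'-t\|\le\tau .
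\end{equation}
For these $t'$ we then have $\alpha_k(a_{t'}x)=\|a_{t'}w\|^{-1}$. Taking $t'=t+\tau\one_{I'\smallsetminus I}$ shows that
\begin{equation}\label{margin}
|(a_tw)_{I'}|\le e^{-\tau}|(a_tw)_I|\qquad\text{for }I'\ne I .
\end{equation}

\begin{lem}\label{mostregular}
For all $\tau\ge1$ and $\eta>0$ there is $C$ with the following property. For every $x$, and in every cube in $\R^d$ of side at least $C$, the non-regular $t$ with $\psi(a_tx)>C$ have relative measure at most $\eta$.
\end{lem}

\begin{proof}
Subdivide the cube into cubes of side between $b$ and $2b$, where $b$ is large. Consider one of them containing a point with $\psi(a_tx)>C$, where $C$ is large in terms of $b$. Suppose that the maximum defining $\psi$ is attained at $k$, by a $k$-vector $w_k$, somewhere in this small cube. By Lemma \ref{isolation}, $w_k$ realizes $\alpha_k$ throughout the small cube. So $\psi(a_tx)$ is built there from at most $2^d$ affine functions with distinct gradients from the list \eqref{grad}. A point is regular if it is at distance more than $\tau$ from the boundary and from the hyperplanes where two of these functions agree. The other points have relative measure $O(\tau/b)$.
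\end{proof}

\section{Predicting digits}\label{digits}

Fix $S=\{1,\dots,m\}$ with $0<m<d$, and put $S'=[d]\smallsetminus S$, $n=d-m$. For a matrix $Y=(Y_{ji})_{j\in S,\,i\in S'}$ let $u(Y)=\left(\begin{smallmatrix}I_m&Y\\0&I_n\end{smallmatrix}\right)$. Then
\[
a_tu(Y)a_{-t}=u(Y^t),\qquad Y^t_{ji}=e^{t_j-t_i}Y_{ji}.
\]
For $I\subset[d]$ put
\[
a(I)=|S\smallsetminus I|,\qquad b(I)=|I\smallsetminus S| .
\]
The next two lemmas restrict the matrices $Z$ for which $u(Z)z$ lies in a given part of $X$. The first one deals with the cusp.

\begin{lem}\label{cusplist}
Let $z\in X$ and $Z,Z'\in[0,1)^{mn}$. Suppose that the time $0$ is regular of type $I$ for both $u(Z)z$ and $u(Z')z$. Then $|Z_{ji}-Z'_{ji}|\ll e^{-\tau}$ for all $j\in S\smallsetminus I$ and $i\in I\smallsetminus S$.
\end{lem}

\begin{proof}
Let $w,w'$ be the $k$-vectors from \eqref{regular}, and assume that $\|w\|\le\|w'\|$. Put $W=Z'-Z$. Then $u(W)w$ is a $k$-vector of $u(Z')z$ of norm $O(\|w'\|)$. If $C_0$ is large enough, Lemma \ref{isolation} shows that it is proportional to $w'$. By \eqref{margin},
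\[
u(W)w=w_I\big(u(W)e_I+O(e^{-\tau})\big).
\]
In $u(W)e_I$ the coefficient of $e_I$ is $1$, and the coefficient of $e_{I\cup\{j\}\smallsetminus\{i\}}$ is $\pm W_{ji}$. Now apply \eqref{margin} to $w'$.
\end{proof}

For the compact part we use measure rigidity, in the following form.

\begin{thm}[{\cite[Theorem 1.3]{EKL} and \cite{LW}}]\label{rigid}
Let $\nu$ be an $A$-invariant ergodic probability measure on $X$ for which some element of $A$ has positive entropy. Then $\nu$ is the invariant measure on a closed orbit of a connected group containing $A$. Up to a permutation of coordinates, this group is the identity component of a block diagonal group with blocks of equal size.
\end{thm}

Consider all partitions of $[d]$ into at least two blocks of equal size, and let $h$ be the largest possible number of pairs in $S\times S'$ which lie in a common block. Then
\begin{equation}\label{hbound}
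h\le d^2/8,\qquad\text{and}\qquad h\le\lfloor d/2\rfloor-1\ \text{ if }m=1 .
\end{equation}
By Theorem \ref{rigid}, the map $g=a_{\one_S}$ has entropy at most $h$ with respect to every $A$-invariant ergodic probability measure other than $\mu_X$.

\begin{lem}\label{thicklist}
Let $\mu$ be a finite $A$-invariant measure which vanishes on a non-empty open set, and let $\eta>0$. For all large $\tau$ there is a bounded open set $O$ with $\mu(O)\ge(1-\eta)\mu(X)$ and the following property. For every $z\in X$, the set $\{Z\in[0,1)^{mn}:u(Z)z\in O\}$ meets at most $e^{(h+1)\tau}$ cubes of the standard grid of side $e^{-\tau}$.
\end{lem}

\begin{proof}
We may assume that $\mu(X)=1$. Almost no $A$-ergodic component of $\mu$ is $\mu_X$. The entropy of the $g$-ergodic component of a point is an $A$-invariant function, so it is at most $h$ almost everywhere.

Choose $\eta_1\in(0,1)$ with $3^{mn\eta_1}\le e^{1/3}$, and a compact set $\Omega$ with null boundary and $\mu(X\smallsetminus\Omega)\le\eta\eta_1/4$. For small $\kappa>0$ there is $\rho>0$ such that, for $y\in\Omega$ and $\|W\|\le e\kappa$, the inequality $\operatorname{dist}(u(W)y,y)\le\rho$ implies $\|W\|\le\kappa$. Let $\mathcal P$ consist of $X\smallsetminus\Omega$ and a finite partition of $\Omega$ into sets of diameter at most $\rho$ with null boundaries. Put $N=\lceil\tau\rceil$. Keep those atoms of $\bigvee_{r=0}^Ng^{-r}\mathcal P$ which lie in $\Omega$, have measure at least $e^{-(h+1/3)N}$, and are outside $\Omega$ for at most $\eta_1N$ of the times $1,\dots,N$. Let $O$ be the union of their interiors. By the Shannon--McMillan--Breiman theorem and Markov's inequality, $\mu(O)\ge1-\eta$ for large $\tau$.

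Fix a kept atom, and split the set of $Z$ with $u(Z)z$ in this atom into $O(1)$ pieces of diameter at most $\kappa$. Suppose that the pieces have diameter at most $\kappa e^{-(r-1)}$. We have
\[
g^ru(Z')z=u\big(e^r(Z'-Z)\big)g^ru(Z)z .
\]
So if the atom is in $\Omega$ at time $r$, the pieces automatically have diameter at most $\kappa e^{-r}$. Otherwise we achieve this by cutting each piece into $3^{mn}$ parts. At time $N$ we have $O(e^{N/3})$ pieces. There are at most $e^{(h+1/3)N}$ kept atoms, and the lemma follows.
\end{proof}

\subsection{Information gain}
Let $\omega$ be a random variable with values in a finite set $\mathcal D$, and let $\cF$ be a finite $\sigma$-algebra. Define the random variable
\[
\gamma(\omega\mid\cF)=\log\big(|\mathcal D|\,\PP(\omega\mid\cF)\big),
\]
where the conditional probability is that of the value actually taken. Its mean is $\log|\mathcal D|-H(\omega\mid\cF)$, which is non-negative and increases with $\cF$. If $\mathcal L\subset\mathcal D$ is an $\cF$-measurable list with $|\mathcal L|\le e^{-l}|\mathcal D|$, then
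\begin{equation}\label{list}
\PP\big(\omega\in\mathcal L,\ \gamma(\omega\mid\cF)<l-r\big)\le e^{-r}\qquad(r\ge0),
\end{equation}
because each value counted has conditional probability less than $e^{l-r}/|\mathcal D|$. Finally, let $f$ be either $\gamma(\omega\mid\cF)$, or $\gamma(\omega\mid\cF)-\gamma(\omega\mid\cG)$ with $\cG\subset\cF$. Then $\E e^{-f}\le1$, and therefore
\begin{equation}\label{pospart}
\E\max(f,0)\le\E f+1 .
\end{equation}

\subsection{The sampling scheme}\label{scheme}
Both remaining proofs argue by contradiction, starting from the same data. We have a sequence $R\to\infty$ and, for each $R$, a point $x_0\in X$ and a set $\mathcal Y\subset[-\frac12,\frac12]^{mn}$ of Lebesgue measure at least $e^{-DR}$. Let $Y$ be uniform on $\mathcal Y$, and put
\[
x=u(Y)x_0,\qquad x_t=a_tx .
\]
The time $t$ is also random. It is the sum of a vector $\theta$, uniform in $[0,\sqrt R]^S\times[-\sqrt R,0]^{S'}$, and a \emph{drift} specified in each proof. The variables $Y$, $\theta$ and the drift are independent. The point $x_t$ will always lie outside a fixed non-empty open set $U$.

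Because of $\theta$, a bounded change of the drift changes the law of $(Y,t)$ by $o(1)$ in total variation. Passing to a subsequence, we may thus assume that the laws of $x_t$ converge vaguely to an $A$-invariant measure $\mu$, and $\mu(U)=0$.

Next we choose a large $\tau$ with $M=e^\tau\in\mathbb N$, and round the drift to multiples of $\tau$. This changes the expectation of any bounded function of $(Y,t)$ by $o(1)$, and does not change $\mu$. The limit $R\to\infty$ is always taken last. Let $O$ be as in Lemma \ref{thicklist}. Vague convergence and Lemma \ref{mostregular} give, for every fixed $C$,
\begin{equation}\label{masses}
\begin{gathered}
\PP(x_t\in O)\ge\mu(O)-o(1),\qquad\PP\big(\psi(x_t)\le C\big)\le\mu(X)+o(1),\\
\PP(t\text{ is not regular for }x)\le\mu(X)+o(1).
\end{gathered}
\end{equation}

For a fixed $t$, let $\cF_t$ be generated by the entrywise integer part $\lfloor Y^t\rfloor$. Define the next digit and its gain by
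\[
\omega_t=\lfloor M\{Y^t\}\rfloor\in\{0,\dots,M-1\}^{mn},\qquad\gamma_t=\gamma(\omega_t\mid\cF_t).
\]
Then $\cF_t$ and $\omega_t$ together generate $\cF_{t+\tau\one_S}$. Suppose that $t_j\ge t_i$ on $S\times S'$, and let $\Sigma=\sum_{S\times S'}(t_j-t_i)$. Counting unit cubes gives $H(\cF_t)\le\Sigma+2mn$. The bound on the density of $Y$ gives $H(\cF_{t+N\tau\one_S})\ge\Sigma+Nmn\tau-DR$. Hence
\begin{equation}\label{budget}
\sum_{s=0}^{N-1}\E\gamma_{t+s\tau\one_S}\le DR+2mn\qquad\text{for all }N .
\end{equation}

For a lower bound, observe that $x_t=u(\{Y^t\})z_t$, where $z_t=u(\lfloor Y^t\rfloor)a_tx_0$ is $\cF_t$-measurable. By Lemma \ref{thicklist}, on the event $x_t\in O$ the digit $\omega_t$ lies in an $\cF_t$-measurable list of at most $M^{h+1}$ elements. By Lemma \ref{cusplist}, on the event that $t$ is regular of type $I$, each of the $a(I)b(I)$ entries of $\omega_t$ indexed by $(S\smallsetminus I)\times(I\smallsetminus S)$ lies in an $\cF_t$-measurable list of $O(1)$ elements. Let $\lambda_t$ be the largest of the following numbers which applies:
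\[
mn-h-1\ \text{ if }x_t\in O;\qquad a(I)b(I)\ \text{ if }t\text{ is regular of type }I;\qquad0 .
\]
Integrating \eqref{list} over $r$ for each of these boundedly many events, we get
\begin{equation}\label{gain}
\E\gamma_t\ge\tau\,\E\lambda_t-O(1).
\end{equation}

\section{Proof of Theorem \ref{alld}}\label{pfalld}

In this section $m=1$.

\begin{prop}\label{row}
Let $U$ be non-empty and open, let $\Omega\subset X$ be compact, and let $D<1-1/d$. For all large $R$ and all $x_0\in\Omega$, the set of $Y\in[-\frac12,\frac12]^{d-1}$ such that
\[
a_{t+se_1}u(Y)x_0\notin U\qquad\text{whenever }\|t\|\le\sqrt R,\ 0\le s\le R
\]
has measure less than $e^{-DR}$.
\end{prop}

\begin{proof}
If not, apply \S\ref{scheme} with the drift $se_1$, where $s$ is uniform in $[0,R]$. Take a small $\eta>0$ and the weights
\[
c_k=\frac{d-k}{d-1}+\eta k(d-k)\qquad(0<k<d).
\]
Write $\partial$ for the derivative in $t$ in the direction $e_1$. At a regular time of type $I$, $|I|=k$, formula \eqref{grad} gives
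\[
1-\frac1d+\partial\psi=O(\eta)+\begin{cases}0&\text{if }1\in I,\\[2pt] \dfrac{d-1}{d-k}&\text{if }1\notin I.\end{cases}
\]
In the second case $a(I)b(I)=k\ge\frac{d-1}{d-k}$. So $\lambda_t\ge1-1/d+\partial\psi-O(\eta)$ at all regular times. By \eqref{hbound}, $\lambda_t\ge1$ when $x_t\in O$.

Choose $C$ as in Lemma \ref{mostregular} and so large that $O\subset\{\psi\le C\}$. At $s=0$ we have $\psi(x_t)=O(\sqrt R)$, so $\E\,\partial\max(\psi,C)\ge-o(1)$. With \eqref{masses} this gives
\[
\E\lambda_t\ge\PP(x_t\in O)+\big(1-\tfrac1d\big)\PP\big(\psi(x_t)>C\big)-O(\eta)-o(1)\ge1-\tfrac1d-O(\eta)-o(1).
\]
On the other hand, \eqref{budget} and \eqref{gain} give $\E\lambda_t\le D+O(1/\tau)+o(1)$. This is a contradiction when $\eta$ is small and $\tau$ is then taken large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{alld}]
The lower bound follows from $\cR\subset\cN$. For the upper bound, fix $U$ and $\Omega$ as above and $D<1-1/d$. Cover $\Omega$ by $e^{o(R)}$ balls of radius $e^{-R^{2/3}}$ with centers in $\Omega$. Let $x_0$ be one of the centers, and let $x=gx_0$ be a point of its ball with $Ax\cap U=\varnothing$.

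For each $j$ write $g=p_ju_j(Y_j)$. Here $u_j(Y_j)$ differs from the identity only in the off-diagonal entries of row $j$, which are $Y_j=(g_{ji}/g_{jj})_{i\ne j}$. The off-diagonal entries in row $j$ of $p_j$ vanish. So conjugation by $a_{t+se_j}$, with $t,s$ as in Proposition \ref{row}, keeps $p_j$ within $o(1)$ of the identity.

It follows that every $Y$ within $e^{-R-R^{2/3}}$ of $Y_j$ satisfies the condition of Proposition \ref{row}, with $j$ in place of $1$ and a fixed smaller open set in place of $U$. Hence the possible $Y_j$ are covered by $e^{(d-1-D+o(1))R}$ cubes of side $e^{-R}$. The matrix $g$ is determined by $Y_1,\dots,Y_d$ and $d-1$ of its diagonal entries. So $\{x\in\Omega:Ax\cap U=\varnothing\}$ has upper box dimension at most $d(d-1-D)+d-1$. Now let $D\to1-1/d$, and take a countable union over $U$ and $\Omega$.
\end{proof}

\section{Proof of Theorem \ref{shallow}}\label{pfshallow}

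We may assume that $L$ is an integer. Put
\[
k_0=10^5L,\qquad K=10^8k_0^2L^2,\qquad J=10^5K^4L,\qquad\ve_1=\frac1{5JK},\qquad\ve=\frac{\ve_1}3,
\]
and let $d$ be large in terms of these numbers. We use $m=\lfloor d/2\rfloor$ and $c_k=k(d-k)/d$.

Suppose that \eqref{shset} fails along a sequence $R\to\infty$. By invariance of $\mu_X$ and Fubini's theorem, for each such $R$ there is $x_0$ for which the set $\mathcal Y$ of $Y\in[-\frac12,\frac12]^{mn}$ with $u(Y)x_0$ in the set from \eqref{shset} has measure at least $e^{-LdR}$.

Minkowski's theorem and the identity $\alpha_k(y)=\alpha_{d-k}(y^*)$ give $\alpha_k(y)\ll\delta(y)^{-\min(k,d-k)}$. Also $c_k\ge\frac12\min(k,d-k)$. So for $Y\in\mathcal Y$ and large $R$
\begin{equation}\label{psibound}
-O(1)\le\psi(x_t)\le\ve_1R\qquad\text{whenever }\|t\|\le R .
\end{equation}

Partition $S$ into sets $P_1,\dots,P_K$ and $S'$ into sets $Q_1,\dots,Q_K$, all of size between $d/3K$ and $d/K$. We apply \S\ref{scheme} with $D=Ld$ and the drift
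\[
\tau\Big(s\one_S+\sum_p\xi_p\one_{P_p}-\sum_q\zeta_q\one_{Q_q}\Big).
\]
Before rounding, $\tau s,\tau\xi_p,\tau\zeta_q$ are independent and uniform in $[0,R/4]$. After rounding, $s,\xi_p,\zeta_q$ are independent and uniform in $\{0,\dots,J\ell-1\}$, where $\ell=\lfloor R/4J\tau\rfloor$.

Let $\omega_t^{pq}$ be the $P_p\times Q_q$ block of $\omega_t$, and put $\gamma_t^{pq}=\gamma(\omega_t^{pq}\mid\cF_t)$. By subadditivity of entropy and \eqref{budget}, for \emph{each fixed} $(\xi,\zeta)$ we have
\begin{equation}\label{budget2}
\sum_{p,q}\E\gamma_t^{pq}\le\E\gamma_t\le5Ld\tau .
\end{equation}
With \eqref{gain} this gives, for large $\tau$,
\begin{equation}\label{lambda}
\E\lambda_t\le6Ld .
\end{equation}

\subsection{Reduction to subspaces of small dimension or codimension}
Take $\eta=1/2$ in Lemma \ref{thicklist}. By \eqref{hbound}, $\lambda_t\ge d^2/9$ when $x_t\in O$. So \eqref{lambda} and \eqref{masses} give $\mu(X)\le108L/d$. For large $d$, the time $t$ is therefore regular with probability at least $0.999$.

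Let $\partial$ be the derivative in the direction $\one_S$. The gradient \eqref{grad} now has entries $-1/k$ on $I$ and $1/(d-k)$ off $I$. So $|\partial\psi|\le1$ almost everywhere, and at a regular time of type $I$
\[
\partial\psi=\frac{a(I)}{d-k}+\frac{b(I)}k-1,\qquad k=|I| .
\]
Integrating in $s$ and using \eqref{psibound}, we get $\E\,\partial\psi\ge-5\ve_1$. Hence
\[
\PP(\partial\psi>-1/5)\ge1/7 .
\]

Consider a regular time with $\partial\psi>-1/5$, and write $a=a(I)$, $b=b(I)$. If $k\le d/2$, then $a=m-k+b$, and so
\[
\frac45<\frac{m-k}{d-k}+\frac b{d-k}+\frac bk\le\frac12+\frac{2b}k .
\]
Thus $b>k/7$ and $a\ge m-6k/7\ge d/15$. If $k>d/2$, the same computation with $b=n-(d-k)+a$ gives $a>(d-k)/7$ and $b\ge d/15$. In both cases
\[
ab\ge\min(k,d-k)\,d/105 .
\]
By \eqref{lambda}, the times of this kind with $\min(k,d-k)>k_0$ have probability at most $630L/k_0<1/100$. The remaining ones have probability at least $1/8$. So one of the following two events has probability at least $1/16$:
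\begin{itemize}
\item[(i)] $t$ is regular of a type $I$ with $|I|\le k_0$ and $I\cap S'\ne\varnothing$;
\item[(ii)] $t$ is regular of a type $I$ with $d-|I|\le k_0$ and $S\not\subset I$.
\end{itemize}
We treat (i), and indicate the changes for (ii) at the end. Let $\mathcal E_q$ be the event that $t$ is regular of a type $I$ with $|I|\le k_0$ and $I\cap Q_q\ne\varnothing$. Then $\PP\big(\bigcup_q\mathcal E_q\big)\ge1/16$.

\subsection{No column block is favored}
Let $\hat\xi,\hat\zeta$ be obtained by rounding the entries of $\xi,\zeta$ down to multiples of $\ell$, and let $\hat t$ be the corresponding time. Write $\PP'$ for probability conditioned on $(Y,\theta,s,\hat\xi,\hat\zeta)$. Under $\PP'$ the variables $\xi_p,\zeta_q$ are independent, and each is uniform on $\ell$ consecutive integers. We claim that
\begin{equation}\label{share}
\PP'(\mathcal E_q)\le2k_0^2/K .
\end{equation}

Fix $k\le k_0$ and all the variables except $\zeta_q$. Increasing $\zeta_q$ by one multiplies the norm of any $k$-vector by at most $e^{\tau k|Q_q|/d}$. So it changes $\log\alpha_k(x_t)$ by at least $-\tau k_0/K$. If $\mathcal E_q$ occurs with $|I|=k$, then by \eqref{regular} the change is at least $\tau(1-k_0/K)$. By \eqref{psibound}, the total change over $\ell$ steps is at most $k_0\ve_1R+O(1)$. Hence the proportion of steps of the second kind is at most $k_0/K+5Jk_0\ve_1=2k_0/K$. Summing over $k$ proves \eqref{share}.

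\subsection{The gain of a block hardly depends on the other blocks}
Let $\cG_t^{pq}\subset\cF_t$ be generated by $\cF_{\hat t}$ and the $P_p\times Q_q$ block of $\lfloor Y^t\rfloor$. Put $\hat\gamma_t^{pq}=\gamma(\omega_t^{pq}\mid\cG_t^{pq})$. We claim that
\begin{equation}\label{nokink}
\E\big(\gamma_t^{pq}-\hat\gamma_t^{pq}\big)\le\frac{4K}J\cdot5Ld\tau .
\end{equation}

Let $F(\xi,\zeta)$ be the mean of $\gamma^{pq}_t$ for fixed $(\xi,\zeta)$. By \eqref{budget2}, $0\le F\le5Ld\tau$. Obtain $(\xi^-,\zeta^-)$ by subtracting $2\ell$ from all entries of $(\xi,\zeta)$ except $\xi_p$ and $\zeta_q$, and suppose that the results are non-negative. The corresponding time $t^-$ satisfies $\omega_{t^-}^{pq}=\omega_t^{pq}$. Every other block is read at time $t^-$ to fewer digits than at time $\hat t$, so $\cF_{t^-}\subset\cG_t^{pq}$. Thus the mean of $\hat\gamma_t^{pq}$ is at least $F(\xi^-,\zeta^-)$. For the other $(\xi,\zeta)$ this mean is at least $0$.

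When we sum over $(\xi,\zeta)$, all values of $F$ cancel except at points with some entry at least $(J-2)\ell$. These points have proportion at most $4K/J$, which proves \eqref{nokink}.

Put $\Lambda=d/4K$. On $\mathcal E_q$, Lemma \ref{cusplist} predicts a column of $\omega_t$ in all but at most $k_0$ of its entries. So for \emph{every} $p$, at least $|P_p|-k_0\ge\Lambda$ entries of $\omega_t^{pq}$ are predicted. By \eqref{list},
\[
\PP\big(\mathcal E_q,\ \gamma_t^{pq}<2\Lambda\tau/3\big)\ll e^{-\Lambda\tau/3}.
\]
By \eqref{nokink}, \eqref{pospart} and Markov's inequality,
\[
\PP\big(\gamma_t^{pq}-\hat\gamma_t^{pq}>\Lambda\tau/3\big)\le240K^2L/J+O(1/\tau).
\]
For large $\tau$, the sum of these bounds over the $K^2$ pairs $(p,q)$ is less than $1/100$. Define
\[
\mathcal H_{pq}=\{\hat\gamma_t^{pq}\ge\Lambda\tau/3\},\qquad\mathcal E'_q=\mathcal E_q\cap\bigcap_p\mathcal H_{pq}.
\]
We have shown that
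\begin{equation}\label{manyE}
\sum_q\PP(\mathcal E_q')\ge1/20 .
\end{equation}

\subsection{Conclusion}
Put $z_{pq}=\PP'(\mathcal H_{pq})$ and $\pi_q=\PP'(\mathcal E'_q)$. Once $(Y,\theta,s,\hat\xi,\hat\zeta)$ is fixed, the event $\mathcal H_{pq}$ depends only on the sum $\xi_p+\zeta_q$. Suppose that it occurs for $r$ of the possible values of this sum. These values have probabilities $(1,2,\dots,\ell,\dots,2,1)/\ell^2$, so $z_{pq}\ge r^2/4\ell^2$. Therefore
\[
\PP'(\mathcal H_{pq}\mid\zeta_q)\le r/\ell\le2\sqrt{z_{pq}} .
\]
Given $\zeta_q$, the events $\mathcal H_{1q},\dots,\mathcal H_{Kq}$ are independent. Hence $\pi_q\le\prod_p2\sqrt{z_{pq}}$. The inequality of arithmetic and geometric means and \eqref{share} now give
\[
\frac1K\sum_pz_{pq}\ge\frac14\pi_q^{2/K}\ge\frac14\sqrt{\pi_q}\ge\frac{\sqrt{K/2}}{4k_0}\,\pi_q .
\]
Taking expectations and using \eqref{manyE}, we obtain
\[
\sum_{p,q}\PP(\mathcal H_{pq})\ge\frac{K\sqrt{K/2}}{80k_0}.
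\]
On the other hand, \eqref{pospart} and \eqref{budget2} show that for large $\tau$
\[
\frac{\Lambda\tau}3\sum_{p,q}\PP(\mathcal H_{pq})\le5Ld\tau+K^2\le6Ld\tau ,
\]
that is, $\sum_{p,q}\PP(\mathcal H_{pq})\le72KL$. Together these give $\sqrt{K/2}\le5760k_0L$, which contradicts the choice of $K$.

In case (ii), rows and columns exchange roles. Let $\mathcal E_p$ be the event that $t$ is regular of a type $I$ with $d-|I|\le k_0$ and $P_p\not\subset I$. On $\mathcal E_p$, Lemma \ref{cusplist} predicts a row of $\omega_t$ in all but at most $k_0$ of its entries. Increasing $\xi_p$ by one multiplies the coordinate of a $k$-vector at $e_I$ by
\[
\exp\Big(\tau\Big(\frac{(d-k)|P_p|}d-|P_p\smallsetminus I|\Big)\Big).
\]
This yields \eqref{share} for $\mathcal E_p$ as before. The rest of the argument is symmetric in $p$ and $q$. Theorem \ref{shallow} is proved. \qed

\section{Concluding remarks}

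\subsection{Small dimensions}
We expect that $\dim\cN=(d-1)^2$ for all $d\ge3$, but we have not proved this. The argument of \S\ref{pfshallow} needs room for many blocks, and that of \S\ref{deduce} neglects a bounded number of coordinates. For $d=3$ our results give only $4\le\dim\cN\le6$.

\subsection{The next stratum}
Lattices which split, up to finite index, along a coordinate plane and its complement have non-dense orbits. They form a set of codimension $4(d-2)$, and most of them lie outside $\cR$. So for large $d$ the codimension of $\cN\smallsetminus\cR$ in $X$ is between $2.4d$ and $4(d-2)$. It would be interesting to know whether the second value is the correct one.

\begin{thebibliography}{KKLM}

\bibitem[BQ]{BQ} Y. Benoist and J.-F. Quint, \textsl{Random walks on finite volume homogeneous spaces}, Invent. Math. \textbf{187} (2012), 37--59.

\bibitem[EKad]{EKad} M. Einsiedler and S. Kadyrov, \textsl{Entropy and escape of mass for $\SL_3(\Z)\backslash\SL_3(\R)$}, Israel J. Math. \textbf{190} (2012), 253--288.

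\bibitem[EKat]{EKat} M. Einsiedler and A. Katok, \textsl{Invariant measures on $G/\Gamma$ for split simple Lie groups}, Comm. Pure Appl. Math. \textbf{56} (2003), 1184--1221.

\bibitem[EKL]{EKL} M. Einsiedler, A. Katok and E. Lindenstrauss, \textsl{Invariant measures and the set of exceptions to Littlewood's conjecture}, Ann. of Math. \textbf{164} (2006), 513--560.

\bibitem[EMM]{EMM} A. Eskin, G. A. Margulis and S. Mozes, \textsl{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math. \textbf{147} (1998), 93--141.

\bibitem[KKLM]{KKLM} S. Kadyrov, D. Kleinbock, E. Lindenstrauss and G. A. Margulis, \textsl{Singular systems of linear forms and non-escape of mass in the space of lattices}, J. Anal. Math. \textbf{133} (2017), 253--277.

\bibitem[K]{K} D. Kleinbock, \textsl{Nondense orbits of flows on homogeneous spaces}, Ergodic Theory Dynam. Systems \textbf{18} (1998), 373--396.

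\bibitem[KM]{KM} D. Kleinbock and G. A. Margulis, \textsl{Bounded orbits of nonquasiunipotent flows on homogeneous spaces}, Amer. Math. Soc. Transl. Ser. 2, \textbf{171} (1996), 141--172.

\bibitem[LW]{LW} E. Lindenstrauss and B. Weiss, \textsl{On sets invariant under the action of the diagonal group}, Ergodic Theory Dynam. Systems \textbf{21} (2001), 1481--1500.

\bibitem[Mar]{Mar} G. A. Margulis, \textsl{Problems and conjectures in rigidity theory}, in: Mathematics: Frontiers and Perspectives, Amer. Math. Soc., Providence, RI, 2000, 161--174.

\bibitem[Mau]{Mau} F. Maucourant, \textsl{A nonhomogeneous orbit closure of a diagonal subgroup}, Ann. of Math. \textbf{171} (2010), 557--570.

\bibitem[R]{R} C. A. Rogers, \textsl{Mean values over the space of lattices}, Acta Math. \textbf{94} (1955), 249--287.

\bibitem[Sh]{Sh} U. Shapira, \textsl{A solution to a problem of Cassels and Diophantine properties of cubic numbers}, Ann. of Math. \textbf{173} (2011), 543--557.

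\end{thebibliography}
\end{document}
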